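\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\Err}{\mathcal R}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}

\begin{document}

\title[nonlinear stability of Kerr in wave coordinates]{The nonlinear stability of the Kerr spacetime in wave coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the vacuum Einstein equation near any subextremal Kerr spacetime in the standard wave coordinates $\Box_gX^\mu=0$. Our starting point is the stability theorem of Hintz, whose gauge is adjusted to the final state. We prove that the wave coordinates determined by the initial data never break down, and that in these coordinates the metric decays at rate $\tau^{-1+\delta}$ to a moving Kerr solution. The center of this solution drifts logarithmically in time, with coefficient twice the radiated four-momentum.
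\end{abstract}
\maketitle

\section{Introduction}
The black hole stability problem asks whether a small perturbation of Kerr initial data evolves to a nearby Kerr spacetime under the vacuum Einstein equation
\begin{equation}\label{VEE}
Ric(g)=0.
\end{equation}
The classical way to make (\ref{VEE}) hyperbolic, used by Choquet-Bruhat \cite{CB}, is to impose the wave coordinate condition
\begin{equation}\label{WC}
\Box_gX^\mu=0.
\end{equation}
Equation (\ref{VEE}) then becomes the reduced Einstein equation
\begin{equation}\label{REE}
g^{\alpha\beta}\pa_\alpha\pa_\beta g_{\mu\nu}=\mathcal N_{\mu\nu}(g)(\pa g,\pa g).
\end{equation}
The Minkowski spacetime is stable by the work of Christodoulou and Klainerman \cite{CK}. Lindblad and Rodnianski \cite{LR1,LR2} later showed that it is also stable as a solution of (\ref{REE}), although this gauge had been expected to fail over long times. Our aim is the corresponding statement for black holes.\\

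The linear stability of Schwarzschild was proved by Dafermos, Holzegel and Rodnianski \cite{DHR} in a double null gauge. Hung \cite{Hung1,Hung2} studied it in the harmonic gauge $\nabla^a(h_{ab}-\frac12(\mathrm{tr}\,h)g_{ab})=0$. He showed that the odd part decays at rate $\tau^{-1+\delta}$ to a linearized Kerr solution. In the even part, however, the mass perturbation grows linearly in this gauge; see also \cite{DB,HHV1}. Johnson \cite{Johnson} and H\"afner, Hintz and Vasy \cite{HHV1,HHV2} obtained linear stability in generalized harmonic gauges. Lindblad and Tohaneanu \cite{LT} treated a semilinear model of (\ref{REE}) on Kerr.\\

Nonlinear stability was proved for Schwarzschild under restrictions on the data \cite{KS1,DHRT1}, and then for slowly rotating Kerr \cite{KS2,GKS,Shen}. Recently Hintz \cite{Hintz} and Szeftel \cite{Szeftel} settled the full subextremal range. All these works use gauges normalized in the future. The closest to (\ref{WC}) is that of \cite{Hintz}, a generalized wave map gauge whose background metric and source terms are found together with the solution. To our knowledge, it was not known whether (\ref{REE}) has global solutions for general data near any black hole, including Schwarzschild.\\

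In this paper we take the spacetime $(\M,g)$ from \cite{Hintz} and solve (\ref{WC}) on it, forward in time. We therefore do not give an independent proof of Kerr stability. What we prove is that the four solutions form a global chart, and we find the asymptotics of $g$ in this chart. The model is the horizon penetrating wave chart $y^\mu$ of Kerr, due to Cook and Scheel \cite{CS}. After a Lorentz transformation, $X=y+\xi$ with
\begin{equation}\label{xi}
\Box_g\xi^\mu=-F^\mu,\qquad F^\mu:=\Box_gy^\mu.
\end{equation}
These are four scalar equations. In the gauge of \cite{Hung1} one meets instead the wave equation on one forms, which has a stationary solution of finite energy.\\

The difficulty in (\ref{xi}) is slow decay. The source is only $O(\tau^{-2+\delta})$, the solution $\xi$ grows, and $g$ differs from Kerr by $\tau^{-1}\log\tau$ in part of the far region. The energy estimates of \cite{MS,DHRT2} require more decay of the metric, and the general linear theory of \cite{Hintz2} gives polynomial bounds. We first give a short direct proof of a polynomial bound, based on the estimates of Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRSR} on exact Kerr. It uses their observation that superradiant frequencies are not trapped, and the red-shift effect \cite{DR} in the microlocal form of Vasy \cite{Vasy}. We then lower the growth rate in finitely many steps, using scaling and rotations in the spirit of \cite{MTT}. The outcome is the following.

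\begin{theorem}[rough version]
Consider vacuum initial data, in the class of \cite{Hintz}, sufficiently close to those of a subextremal Kerr spacetime of mass $M_0$. Then the solution of (\ref{REE}) exists for all future time outside a spacelike tube contained in the black hole. It decays at rate $\tau^{-1+\delta}$, uniformly in space, to a nearby Kerr metric in wave coordinates. This Kerr metric is boosted with a small velocity $\mathbf v$, and at time $X^0$ it is centered at
\begin{equation}\label{center}
\mathbf v\,\big(X^0-2M_0\log X^0\big)+\mathbf c+o(1).
\end{equation}
\end{theorem}

Thus whenever the black hole recoils, it leaves every bounded neighborhood of every straight line. Logarithmic deviations of this kind are known from perturbative work on soft graviton theorems \cite{SSS,BC}. The $1/t$ field which causes them was found near Minkowski by Lindblad \cite{Lindblad}. Here the law is proved for the full nonlinear evolution of a black hole.\\

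Section 2 collects the notation and the results we quote, and closes with the precise theorem. Section 3 proves polynomial bounds for waves on $(\M,g)$. Section 4 sharpens them and constructs the chart. Section 5 proves (\ref{center}). Two computations on exact Kerr are left to the appendix.

\section{Preliminary}
\subsection{Kerr spacetime}
Let $b=(M,\mathbf a)$ with $a=|\mathbf a|<M$. Put $r_\pm=M\pm\sqrt{M^2-a^2}$, $\Delta_b=(r-r_+)(r-r_-)$ and $\varrho^2=r^2+a^2\cos^2\theta$. We use ingoing coordinates $(v,r,\omega)$, where $\omega=(\theta,\varphi)\in S^2$ has its pole along $\mathbf a$. For a covector $\zeta=-E\,dv+p\,dr+\zeta_\theta d\theta+\zeta_\varphi d\varphi$, the Kerr metric $g_b$ is given by
\begin{equation}\label{G}
G:=\varrho^2g_b^{-1}(\zeta,\zeta)=\Delta_bp^2-2\big((r^2+a^2)E-a\zeta_\varphi\big)p+\zeta_\theta^2+\Big(\frac{\zeta_\varphi}{\sin\theta}-aE\sin\theta\Big)^2.
\end{equation}
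The coordinates $y=(t,\by)$ of \cite{CS} are
\begin{equation}\label{CS}
t=v-r-2M\log(r-r_-),\qquad \by=(r-M)\omega+\mathbf a\times\omega.
\end{equation}
We write $s=|\by|$ and $T=\pa_t$. The Minkowski metric is $m$, and $e_0=(1,0,0,0)$.

\begin{lemma}\label{kerr}
The functions $y^\mu$ form a chart on $\{r>M\}$. For $r_0>M$, the set $\{r\ge r_0\}$ is the product of $\R$ and the exterior of an ellipsoid. Moreover $\Box_{g_b}y^\mu=0$, $dt$ is timelike, and
\[
(g_b)_{\mu\nu}=m_{\mu\nu}+\frac{2M}s\delta_{\mu\nu}+O(r^{-2}).
\]
The bound on the remainder persists after applying $r\pa_i$ any number of times.
\end{lemma}

The proof is in the appendix. We fix subextremal parameters $b_0=(M_0,\mathbf a_0)$ and a radius $r_0\in(M_0,r_+(b_0))$. The parameters $b$ are always close to $b_0$, and we work in $\{r\ge r_0\}$. We fix $R$ large, in particular so that $T$ is uniformly timelike for $r\ge R/4$, and set $\K=\{r_0\le r\le R\}$.

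\subsection{vector fields and norms}
Let $\tau=1+|t|+r$, $q=1+|t-s|$, $L=\pa_t+\pa_s$ and $\underline L=\pa_t-\pa_s$. We use two families of commutators. The first is
\[
\Gamma\in\{\pa_\mu,\quad S=t\pa_t+\chi y^i\pa_i,\quad \Omega_{ij}=\chi(y^i\pa_j-y^j\pa_i)\},
\]
where $\chi(r)$ vanishes near $r_0$ and equals $1$ for $r\ge R$. The second family is denoted by $Z$. It consists of $t\pa_t$ and $r\pa_i$ for $r\le t/5$, and of the translations, rotations, boosts and scaling of $m$ for $r\ge t/4$. The two sets are joined by a partition of unity in $r/t$. Bounds on $Z^Iw$ imply the same bounds on $\Gamma^Iw$. Where $q\approx\tau$, the family $Z$ is equivalent to $\{\tau\pa_t,r\pa_i\}$. Let $\bar\pa$ stand for $L$ and the angular derivatives. For $r\ge t/4\geq 0$ we have the standard inequalities
\begin{equation}\label{klain}
q|\pa w|+\tau|\bar\pa w|\ls|Zw|,\qquad \tau q|\Box_mw|\ls|Z^{\le2}w|.
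\end{equation}

Fix $c_0>0$ so small that $t-cr$ has uniformly timelike gradient for $0\le c\le4c_0$, and fix $t_0\geq1$ large. A smooth function is called \emph{forward} if it is supported in $\{t\ge t_0+c_0r\}$. On this set $\tau\approx t$. With $\M_\la=\{r\ge r_0,\ t\le\la\}$, we define for forward functions
\begin{align*}
\|\psi\|_{LE^k_\la}&=\|r^{-1/2}\pa^{\le k}\pa\psi\|_{L^2(\M_\la)}+\|r^{-3/2}\psi\|_{L^2(\M_\la)},\\
\|f\|_{LE^{*k}_\la}&=\|r^{1/2}\pa^{\le k}f\|_{L^2(\M_\la)}.
\end{align*}
Sobolev norms are spacetime norms unless a time is indicated. The support condition gives
\begin{equation}\label{triv}
\|\pa\psi\|_{H^k(\M_\la)}\ls\la^{1/2}\|\psi\|_{LE^k_\la},\qquad \|f\|_{LE^{*k}_\la}\ls\la^{1/2}\|f\|_{H^k(\M_\la)}.
\end{equation}
Bounds in $\la$ are meant for all $\la\ge1$. An exponent $N+$ means $N+\delta$, where $\delta>0$ can be prescribed.

\begin{lemma}\label{interp}
Suppose that all $\Gamma^Iw$ are bounded by one fixed power of $\tau$, and that $|w|\ls\tau^{N+}$. Then $|\Gamma^Iw|\ls\tau^{N+}$. The same holds with $Z$ in place of $\Gamma$. It also holds for bounds on $\|r^\beta\Gamma^I w\|_{L^2(\M_\la)}$ by powers of $\la$.
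\end{lemma}
\begin{proof}
For $u$ on $[0,1]$ with values in a normed space, the Landau--Kolmogorov inequality gives
\[
|u'(0)|\ls(\sup|u|)^{1-1/j}(\sup|u|+\sup|u^{(j)}|)^{1/j}.
\]
We apply it with $j$ large along the flow of each vector field, and induct on $|I|$. In unit time these flows change $\tau$ and $r$ by bounded factors. Near $r=r_0$ we write each field as a difference of two fields pointing into the domain.
\end{proof}

\subsection{wave equation on Kerr}
The next result is contained in \cite[Theorems 3.1, 3.2 and Corollary 3.1]{DRSR}. It is stated there for $r\ge r_+$. As noted in the introduction of that paper, the red-shift estimate extends such bounds to $r\ge r_0$.

\begin{theorem}\label{DRSR}
Let $\Box_{g_b}\psi=0$ in $\{t\ge0,\ r\ge r_0\}$, with data of bounded support. Put $E_k(t)=\|\pa^{\le k}\pa\psi(t)\|_{L^2}$. Then, locally uniformly in $b$,
\[
E_k(t)\ls E_k(0),\qquad \|\psi\|_{H^1(\K\cap\{t\ge0\})}\ls E_1(0).
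\]
If the data are supported in $\{r\le R'\}$, then $\|\psi(t)\|_{L^2(r\le R')}\ls_{R'}(1+t)^{-4/3}E_{k_0}(0)$ for a fixed $k_0$.
\end{theorem}

In the appendix we deduce the inhomogeneous version.

\begin{corollary}\label{inhom}
Let $\Box_{g_b}\psi=f$, where $\psi$ vanishes for $t\ll0$ and has bounded support on bounded time intervals. For all $k$ and $\delta>0$ there is $k'$ such that
\begin{gather}
\|\psi\|_{H^1(\K\cap\M_\la)}\ls\int_{-\infty}^\la\|\pa^{\le1}f(t)\|_{L^2}\,dt,\label{K1}\\
\|r^{-1/2-\delta}\pa^{\le k}\pa\psi\|_{L^2}+\|r^{-3/2-\delta}\psi\|_{L^2}\ls\|r^{1/2+\delta}\pa^{\le k'}f\|_{L^2}.\label{K2}
\end{gather}
\end{corollary}

For forward $\psi$, cutting off $f$ in time turns (\ref{K2}) into
\begin{equation}\label{K3}
\|\psi\|_{LE^k_\la}\ls\la^{0+}\|\Box_{g_b}\psi\|_{LE^{*k'}_{2\la}}.
\end{equation}
Next apply (\ref{K2}) to $\chi(t/\la)w(\by)$ with $\chi\in C_c^\infty$, and let $\la\to\infty$. With $P_0=g_b^{ij}\pa_i\pa_j$ we get
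\begin{equation}\label{K4}
\|r^{-1/2-\delta}\pa w\|_{L^2(d\by)}\ls\|r^{1/2+\delta}\pa^{\le k'}P_0w\|_{L^2(d\by)}.
\end{equation}
By a spatial cutoff, (\ref{K4}) holds for small $\delta$ whenever $(r\pa)^\alpha w=O(r^{-1})$ at infinity.

\subsection{perturbed spacetimes}
Let $\Sigma=\{t=\mathfrak t(r),\ r\ge M_0\}$ be the spacelike hypersurface of the Kerr spacetime $g_{b_0}$ used in \cite{Hintz}. It is a Boyer--Lindquist slice for large $r$. Denote its data by $(\mathsf g_0,\mathsf k_0)$. On $\Sigma'=\Sigma\cap\{2r\ge M_0+r_0\}$, the coordinates (\ref{CS}) for $b_0$ define an embedding $\iota_0$ into $\R^{1+3}$. Let $\mathsf n_0$ be its future unit normal.

\begin{definition}\label{def}
Fix $\eta\in(0,\frac12]$. An \emph{$(\ep,n)$-perturbation} consists of parameters $b$ with $|b-b_0|\le\ep$, an embedding $\iota:\Sigma'\to\R^{1+3}$, and a smooth solution $g=g_b+h$ of (\ref{VEE}). The solution is defined on the part $\M$ of $\{r\ge r_0\}$ lying on or above $\iota(\Sigma')$, and induces data $(\mathsf g,\mathsf k)$ through $\iota$. In the coordinates (\ref{CS}) for $b$ we require, for $|I|,|\alpha|\le n$,
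\begin{gather}
|Z^Ih|\le\ep\,r^{1+\eta}\tau^{-2-\eta}\quad\text{for } r\le t/5,\label{Ha}\\
|Z^Ih|\le\ep\,\tau^{-1+1/n},\qquad |\pa^\alpha\pa h|\le\ep\,\tau^{-1},\label{Hb}\\
|(r\pa)^\alpha(\iota-\iota_0)|\le\ep r,\qquad |(r\pa)^\alpha(\mathsf g-\mathsf g_0)|+r|(r\pa)^\alpha(\mathsf k-\mathsf k_0)|\le\ep r^{-1-\eta}.\label{Hc}
\end{gather}
\end{definition}

Fix $\eta_0>0$ and a finite set $\mathcal E\subset[1+\eta_0,3]\times\mathbb N_0$. A smooth solution of the constraint equations on $\Sigma$ is \emph{admissible} if the components of $\mathsf g-\mathsf g_0$ and $r(\mathsf k-\mathsf k_0)$ have the form
\[
\sum_{(\beta,j)\in\mathcal E}r^{-\beta}(\log r)^ju_{\beta,j}(\omega)+u^\flat,
\]
and the following \emph{$d$-norm} is finite for every $d$:
\[
\sum\|u_{\beta,j}\|_{H^d(S^2)}+\|r^{3+\eta_0}(r\pa)^{\le d}u^\flat\|_{L^2(dr\,d\omega/r)}.
\]
For example, data which agree with Kerr outside a compact set are admissible.

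\begin{theorem}[Hintz \cite{Hintz}]\label{thmH}
There is $\eta>0$ with the following property. For all $\ep>0$ and $n$ there are $d$ and $\ep'>0$ such that the maximal development of admissible data with $d$-norm at most $\ep'$ contains an $(\ep,n)$-perturbation.
\end{theorem}

This is the main result of \cite{Hintz} in our notation. The rates displayed in \cite[Theorem 1.1]{Hintz} are $r^{-1}(r/t)^{2+\eta}$ for $r\le t/4$, $t^{-1}\log t$ for $t/4\le r\le3t/4$, and $r^{-1}$ for $r\ge3t/4$. We also use three features of the construction which that simplified statement does not spell out. First, the solution is b-regular, so the rates persist under the fields $Z$. Near the light cone this is up to logarithms, because the retarded time is $t-s+O(\log r)$; translations produce no logarithms. Second, the data are attained on a boosted copy of $\Sigma$. Third, the solution comes from a Nash--Moser iteration, so that $h$, $b-b_0$ and the boost are small with the data. The passage to the coordinates (\ref{CS}) is stationary, has Jacobian $I+O(r^{-1})$ at infinity, and preserves these bounds. We use Theorem \ref{thmH} as a black box, and only in Corollary \ref{cor}.\\

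On an $(\ep,n)$-perturbation with $\ep$ small, $t$ is a time function and $\{r=r_0\}$ is a spacelike future boundary. Hence there are unique functions $X^\mu$ on $\M$ with
\begin{equation}\label{X}
\Box_gX^\mu=0,\qquad X^\mu\circ\iota=\iota_0^\mu,\qquad \mathsf nX^\mu=\mathsf n_0^\mu,
\end{equation}
where $\mathsf n$ is the future unit normal of $\iota$. This is the usual choice of wave coordinates with the lapse and shift of the unperturbed data. It does not refer to the final state.

Every estimate below is read as follows. Given $\delta$ and the number of derivatives on the left, it holds if $n$ is large and $\ep$ is small. When a hypothesis is made for all orders, each conclusion uses only finitely many of them. We can now state the main result.

\begin{theorem}[precise version]\label{main}
For all $k$ and $\delta>0$ there are $n$, $\ep_0>0$ and $C$ such that every $(\ep,n)$-perturbation with $\ep\le\ep_0$ has the following properties.
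\begin{enumerate}
\item The map $X:\M\to\R^{1+3}$ is a proper embedding.
\item There are a Lorentz transformation $\Lambda$ with $|\Lambda-I|\le C\ep$ and a smooth curve $z=(z^0,\mathbf z):\R\to\R^{1+3}$ such that, in the wave coordinates $x=\Lambda^{-1}X$,
\[
\Big|\pa^\alpha\Big(g_{\mu\nu}(x)-(g_b)_{\mu\nu}\big(\bx-\mathbf z(x^0)\big)\Big)\Big|\le C\ep(1+|x|)^{-1+\delta},\qquad|\alpha|\le k.
\]
For bounded $\by$ we have $x=y+z(t)+O(t^{-1+\delta})$.
\item Let $P=M_0\Lambda^{-1}e_0-Me_0$ be the initial minus the final four-momentum. As $t\to\infty$,
\[
z(t)=2P\log t+z_\infty+O(t^{-\eta^2/12}).
\]
\end{enumerate}
\end{theorem}

By (1), the components of $g$ in the chart $X$ solve the Cauchy problem for (\ref{REE}) on $X(\M)$. The solution of this problem is unique, so we obtain:

\begin{corollary}\label{cor}
For every subextremal $b_0$, every $k$ and every $\delta>0$ there is $d$ such that the following holds. For admissible data with small $d$-norm and gauge data as in (\ref{X}), the solution of (\ref{REE}) exists on the whole region bounded by the initial hypersurface and a spacelike tube inside the black hole. It satisfies (2) and (3).
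\end{corollary}

\section{Estimate for the energy}
In this section $\psi$ is forward and $\Box_g\psi=f$. We write
\[
Q=\Box_g-\Box_{g_b}=(g^{\mu\nu}-g_b^{\mu\nu})\pa_\mu\pa_\nu+F^\mu\pa_\mu,\qquad |F|\ls|\pa h|+r^{-2}|h|.
\]
In the first two subsections we use only the bounds
\begin{equation}\label{weak}
|h|\ls\ep r\tau^{-1},\qquad|\pa^\alpha\pa h|\ls\ep\tau^{-1},\qquad|\pa^\alpha h|\ls\ep\tau^{-2}\ \text{ in }\K.
\end{equation}
Fix $k\ge2$ and $r_0<r_1<r_2<r_3<r_+$. Let $0<\sigma\le\sigma_k$ with $\sigma_k$ small. Put $u=e^{-\sigma t}\psi$ and $\|w\|_{k,\sigma}=\|e^{-\sigma t}\pa^{\le k}w\|_{L^2}$. We assume for now that $\|\pa\psi\|_{k+1,\sigma}<\infty$. The error terms are collected in
\[
\Err=\sigma^{-1}\|f\|_{k,\sigma}^2+\ep\int t^{-1}e^{-2\sigma t}|\pa^{\le k}\pa\psi|^2+\|u\|^2_{H^1(\K)}.
\]

\subsection{red-shift}
Let $\mathcal C$ be the set of nonzero covectors dual to future null vectors of $g_b$. The $T$-energy fails to be positive on the part of $\mathcal C$ where $E\le0$, so we estimate this part first. We use the uniform pseudodifferential calculus on $\R^4$. Our operators commute with $T$, and their kernels are supported close to the diagonal and inside $\K\times\K$.

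\begin{lemma}\label{red}
There is an operator $B$ of order zero, elliptic on $\pm(\mathcal C\cap\{E\le0,\ r\ge r_1\})$, such that $\|Bu\|_{H^{k+1}}^2\ls\Err$.
\end{lemma}
\begin{proof}
The vector $-\pa_r$ of the ingoing chart is future null. Hence $p\ge0$ on $\mathcal C$, and equality holds only in the direction of $-\pa_r$, where $E>0$. Choose $c>0$ with $4Rc\le r_0-M$, and so small that $\mathcal C\cap\{E\le cp\}$ lies over $r<R/4$. On this set $p\approx|\zeta|$ by compactness. By (\ref{G}), the Hamilton vector field satisfies there
\[
H_GE=0,\qquad H_Gp=-2(r-M)p^2+4rEp\le-(r_0-M)p^2.
\]
In particular $H_G(E/p)>0$ where $E>0$. Also $H_Gr<0$ for $r\le r_1$, since $\nabla r$ is future timelike there. The strict signs persist in a conic neighborhood. For $\frac32\le\ell\le k+1$ we define on this neighborhood
\[
\mathsf a=p^{\ell-1/2}\,\chi_1(E/p)\,\chi_2(r)\,\chi_3(G/|\zeta|^2),
\]
and extend by zero. The cutoff $\chi_1$ is non-increasing, equals $1$ on $(-\infty,c/2]$ and is supported in $(-\infty,c)$. The cutoff $\chi_2$ is non-decreasing, vanishes near $r_0$ and equals $1$ for $r\ge r_1$. The cutoff $\chi_3$ equals $1$ near $0$ and has small support. Then
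\[
-H_G\mathsf a^2\ge c'|\zeta|\mathsf a^2-\mathsf e^2,
\]
where $c'>0$ and $\mathsf e$ has order $\ell$ and is supported away from $\{G=0\}$.

Write $e^{-\sigma t}\varrho^2\Box_ge^{\sigma t}=P_b+\sigma P_1+P_2$ on $\K$. Here $P_b=\varrho^2\Box_{g_b}$ is symmetric for $dv\,dr\,d\omega$. The operator $P_1$ has order one and bounded coefficients, and $P_2$ has order two and real coefficients of size $\ep t^{-2}$. Let $A$ quantize $\mathsf a$. We pair the equation with $A^*Au$ and take the imaginary part. The term $P_b$ gives the commutator with symbol $-H_G\mathsf a^2$. The term $P_2$ gives $A^*AP_2-P_2^*A^*A$, which has order $2\ell$ and size $\ep t^{-2}$. The sharp G\aa rding inequality yields
\begin{align*}
\|Au\|_{H^{1/2}}^2\ls{}&\|f\|^2_{k,\sigma}+\sigma\|Au\|^2_{H^{1/2}}+\ep\|t^{-1}u\|^2_{H^\ell(\K)}\\
&+\|\mathrm{Op}(\mathsf e)u\|_{L^2}^2+\|A'u\|^2_{H^{\ell-1/2}}+\|u\|_{L^2(\K)}^2,
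\end{align*}
where $A'$ has order zero and is microsupported as close to $\operatorname{supp}\mathsf a$ as we like. The second term is absorbed. The elliptic estimate for $P_b+\sigma P_1$ bounds the fourth term by $\Err$. Thus
\[
\|Au\|^2_{H^{1/2}}\ls\Err+\|A'u\|^2_{H^{\ell-1/2}}.
\]
We start with $\ell=k+1$. The last term is estimated by the same inequality, with $\ell-\frac12$ in place of $\ell$ and slightly larger cutoffs. After $2k$ steps it is bounded by $\|u\|^2_{H^1(\K)}$. The cone $-\mathcal C$ follows by complex conjugation.
\end{proof}

\subsection{$T$ vector field}
\begin{proposition}\label{HF}
We have $\sigma\|\pa\psi\|_{k,\sigma}^2\ls\Err$.
\end{proposition}
\begin{proof}
Let $\phi=T^k\psi$, and let $\mathbb T$ be its stress-energy tensor. By (\ref{weak}), the deformation tensor of $T$ is $O(\ep t^{-1})$ and
\[
|\Box_g\phi|\ls|T^kf|+\ep t^{-1}|\pa^{\le k}\pa\psi|.
\]
Take $\chi(r)$ with $\chi=0$ for $r\le r_1$, $\chi=1$ for $r\ge r_2$, $\chi'=\beta_0^2$ and $\chi=\beta_1^2+\beta_2^2$. The $\beta_i$ are smooth, $\beta_1$ vanishes for $r\geq 3R/4$, and $\beta_2$ vanishes for $r\le R/2$. The divergence theorem for $e^{-2\sigma t}\chi\mathbb T(T,\cdot)$ gives
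\begin{equation}\label{Tid}
\int e^{-2\sigma t}\Big(2\sigma\chi\,\mathbb T(T,-\nabla t)+\beta_0^2\,\mathbb T(T,\nabla r)\Big)\ls\Err':=\Err+\|f\|_{k,\sigma}\|\pa\psi\|_{k,\sigma}.
\end{equation}
In $\K$ we may replace $g$ by $g_b$ on the left, at a cost of $C\Err$.

Let $(\beta,N)$ be $(\beta_0,\nabla r)$ or $(\beta_1,-\nabla t)$, so that $N$ is future timelike on $\operatorname{supp}\beta$. As a quadratic form in $\psi$, $\mathbb T(T,N)$ has an even symbol which equals $E^{2k+1}|\zeta(N)|$ on $\mathcal C$. This symbol becomes positive everywhere after adding large multiples of $G^2|\zeta|^{2k-2}$ and of $|\zeta|^{2k+2}$ times the symbol of $B^*B$. By G\aa rding's inequality, the equation and Lemma \ref{red},
\begin{equation}\label{garding}
\int e^{-2\sigma t}\beta^2\,\mathbb T(T,N)\ge c\|\beta u\|^2_{H^{k+1}}-C\|u\|^2_{H^k(U)}-C\Err,
\end{equation}
where $U$ is a neighborhood of $\operatorname{supp}\beta$.

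For $\beta_0$ we take $U=\{r_0\le r\le r_3\}$. The level sets of $r$ in $U$ are spacelike for $g$. The energy estimate in the $r$ direction, run both ways, gives
\[
\|u\|_{H^{k+1}(U)}\ls\|\beta_0u\|_{H^{k+1}}+\|f\|_{k,\sigma}.
\]
After interpolating $H^k(U)$ between $H^{k+1}(U)$ and $L^2(U)$, the right side of (\ref{garding}) is at least $c\|u\|^2_{H^{k+1}(U)}-C\Err$. For $\beta_1$ we take $U=\K$. On $\operatorname{supp}\beta_2$ we have $\mathbb T(T,-\nabla t)\approx|\pa\phi|^2$. Therefore (\ref{Tid}) implies
\[
\sigma\|u\|^2_{H^{k+1}(r\le R/2)}+\sigma\|\pa T^k\psi\|_{0,\sigma}^2\ls\Err'+\sigma\|\pa\psi\|^2_{k-1,\sigma}.
\]
For $r\ge R/4$ the operator $g^{ij}\pa_i\pa_j$ is elliptic, so the equation recovers the remaining derivatives of order $k+1$. We may thus replace the left side by $\sigma\|\pa\psi\|^2_{k,\sigma}$. By interpolation, we may replace the last term by $\sigma\|\pa\psi\|^2_{0,\sigma}$. This term is $O(\Err')$, by the energy identity for a stationary timelike vector field equal to $T$ outside $\K$. Cauchy--Schwarz finishes the proof.
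\end{proof}

\subsection{combination}
The term $\|u\|_{H^1(\K)}$ is handled by (\ref{K1}). This requires $|h|\ls\ep/t$, which we know only for $r\le t/5$. We therefore proceed in time steps during which the rest of the spacetime cannot influence $\K$.

\begin{lemma}\label{dyadic}
For $k\ge2$ and $\la'=1.01\la$,
\[
\|\pa\psi\|_{H^k(\M_{\la'})}\le C_k\Big(\|\pa\psi\|_{H^k(\M_\la)}+\la\|f\|_{H^k(\M_{\la'})}\Big).
\]
\end{lemma}
\begin{proof}
For bounded $\la$ this is the standard energy estimate, so let $\la$ be large. Let $\chi(t/\la)$ vanish for $t\le0.99\la$ and equal $1$ for $t\ge\la$. We have $\Box_gt=O(\ep/t)$ and $\|\psi\|_{L^2(\M_\la)}\le\la\|T\psi\|_{L^2(\M_\la)}$. Hence $f'=\Box_g(\chi\psi)$ satisfies
\[
\|f'\|_{H^k(\M_{\la'})}\ls\|f\|_{H^k(\M_{\la'})}+\la^{-1}\|\pa\psi\|_{H^k(\M_\la)}.
\]
Extend $f'$ from $\M_{\la'}$, with comparable norm and support in $t\le1.02\la$. Split $f'=f_1+f_2$, with $f_1$ supported in $r\le0.1\la$ and $f_2$ in $r\ge0.05\la$. Let $\psi_1,\psi_2$ be the forward solutions. It suffices to show $\|\pa\psi_i\|_{H^k(\M_{\la'})}\ls\la\|f_i\|_{H^k}$.

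For large $r$ the speed of propagation is less than $2$. So up to time $\la'$, $\psi_2$ is supported in $r\ge0.01\la$. There all derivatives of $g$ are $O(\la^{-1})$, and the standard energy estimate applies.

Up to time $\la'$, $\psi_1$ is supported in $r\le0.14\la$. We may therefore multiply $h$ by a cutoff at scale $\la$ supported in $\{r\le0.16\la,\ |t-\la|\le0.1\la\}$. By (\ref{Ha}), the new metric satisfies (\ref{weak}), and the coefficients of $Q$ and their derivatives are $O(\ep/\la)$. The metric equals $g_b$ for $t\ge1.1\la$, so the weighted norms of $\psi_1$ are finite by Theorem \ref{DRSR}. Take $\sigma=1/\la$. Applying (\ref{K1}) to $\Box_{g_b}\psi_1=f_1-Q\psi_1$ gives
\[
\|\psi_1\|^2_{H^1(\K)}\ls\la\|f_1\|^2_{H^1}+\ep^2\sigma\|\pa\psi_1\|^2_{2,\sigma}.
\]
Since $t^{-1}\ls\sigma$ on $\operatorname{supp}\psi_1$, we get $\Err\ls\la\|f_1\|^2_{H^k}+\ep\sigma\|\pa\psi_1\|^2_{k,\sigma}$. Proposition \ref{HF} gives the claim.
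\end{proof}

Iterating the lemma gives polynomial growth, with an exponent depending on $k$. We next remove this dependence. Fix $N_0\ge2$ with $1.01^{N_0}\ge2C_2$. By (\ref{Hb}) and dyadic summation, for $N\ge1$,
\begin{equation}\label{Q}
\|\pa\psi\|_{H^{k+1}(\M_\la)}\ls\la^{N+}\quad\Longrightarrow\quad\|Q\psi\|_{H^k(\M_\la)}\ls\la^{N-1+}.
\end{equation}

\begin{proposition}\label{poly}
Let $N\ge N_0$.
\begin{enumerate}
\item If $\|f\|_{H^k(\M_\la)}\ls\la^{N-1+}$ for all $k$, then $\|\pa\psi\|_{H^k(\M_\la)}\ls\la^{N+}$ for all $k$.
\item If $\|f\|_{LE^{*k}_\la}\ls\la^{N+}$ for all $k$, then $\|\psi\|_{LE^k_\la}\ls\la^{N+}$ for all $k$.
\item If $\|\Gamma^If\|_{LE^{*0}_\la}\ls\la^{N+}$ for all $I$, then $\|\Gamma^I\psi\|_{LE^0_\la}\ls\la^{N+}$ for all $I$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Lemma \ref{dyadic} gives the claim for $k=2$, and some polynomial bound for each $k$. By (\ref{Q}) and (\ref{K1}), the case $k=2$ implies $\|\psi\|_{H^1(\K\cap\M_\la)}\ls\la^{N-1/2+}$. The function $J(\sigma)=\|\pa\psi\|^2_{k,\sigma}$ is finite, and the integral in $\Err$ equals $2\int_\sigma^\infty J$. The part of this integral over $[\sigma_k,\infty)$ is bounded. For $N'>N$, Proposition \ref{HF} therefore reads
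\[
\sigma J(\sigma)\le C\ep\int_\sigma^{\sigma_k}J+C'\sigma^{1-2N'},\qquad0<\sigma\le\sigma_k.
\]
If $C\ep\le1$, Gronwall's inequality gives $J(\sigma)\ls\sigma^{-2N'}$. Now take $\sigma=\min(\sigma_k,1/\la)$.

(2) Let $\psi_b$ be the forward solution of $\Box_{g_b}\psi_b=f$. By (\ref{K3}) and (\ref{triv}), $\|\pa\psi_b\|_{H^k(\M_\la)}\ls\la^{N+1/2+}$. Since $\Box_g(\psi-\psi_b)=-Q\psi_b$, (\ref{Q}) and (1) give the same bound for $\pa\psi$. Then $\|Q\psi\|_{LE^{*k}_\la}\ls\la^{N+}$ by (\ref{Q}) and (\ref{triv}). We conclude by applying (\ref{K3}) to $\Box_{g_b}\psi=f-Q\psi$.

(3) By Lemma \ref{kerr} and (\ref{Hb}), both $[\Box_g,S]-2\Box_g$ and $[\Box_g,\Omega_{ij}]$ have the form $c^{\mu\nu}\pa_\mu\pa_\nu+c^\mu\pa_\mu$ with $|\Gamma^Ic|\ls r^{-1}\tau^{0+}$. Such an operator maps $LE_\la^{k+1}$ to $LE^{*k}_\la$ with norm $O(\la^{0+})$. We apply (2) and induct on the number of fields $S$ and $\Omega_{ij}$, for all numbers of translations at once.
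\end{proof}

\section{Estimate for $\xi$}
\subsection{source term}
Near the light cone, (\ref{Hb}) only gives $F=O(\ep\tau^{-1})$. The Einstein equation improves this by almost one power.

\begin{lemma}\label{source}
We have $|Z^IF|\ls\ep\tau^{-2+}$.
\end{lemma}
\begin{proof}
Where $q\approx\tau$ this follows from (\ref{Ha}) and (\ref{Hb}). Let $t/2\le s\le2t$. There $|Z^IF|\ls\ep\tau^{-1+}q^{-1}$ by (\ref{klain}). In any coordinates,
\[
2Ric_{\mu\nu}=-g^{\alpha\beta}\pa_\alpha\pa_\beta g_{\mu\nu}-g_{\mu\alpha}\pa_\nu F^\alpha-g_{\nu\alpha}\pa_\mu F^\alpha+\mathcal N'_{\mu\nu}(g)(\pa g,\pa g).
\]
We subtract this identity for $g_b$ from the one for $g$, and lower indices with $m$. By (\ref{klain}), $\Box_mh=O(\ep\tau^{-2+}q^{-1})$ and all quadratic terms are $O(\ep\tau^{-2+}q^{-2})$. Hence
\[
\pa_\mu F_\nu+\pa_\nu F_\mu=O(\ep\tau^{-2+}q^{-1}).
\]
Now $\pa_\mu+L_\mu\pa_t$ is a combination of the $\bar\pa$, and $\bar\pa F=O(\ep\tau^{-2+}q^{-1})$. The map $V\mapsto L_\mu V_\nu+L_\nu V_\mu$ is injective, so $\pa_tF=O(\ep\tau^{-2+}q^{-1})$. Integrating in $t$ from $t=2s$ gives $F=O(\ep\tau^{-2+})$. Lemma \ref{interp} gives the derivatives.
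\end{proof}

\subsection{decay estimate}
\begin{theorem}\label{decay}
Let $\psi$ be forward, and let $f=\Box_g\psi$ satisfy $|Z^If|\ls\tau^{-2+}$ for all $I$. Then
\begin{gather}
|\Gamma^I\psi|+\tau|\Gamma^I\pa\psi|\ls\tau^{0+},\label{d1}\\
|Z^I\pa\psi|\ls\tau^{-1+}\ \text{ for }r\le t/2,\qquad q|\pa^2\psi|\ls\tau^{-1+}\ \text{ for }r\ge t/2.\label{d2}
\end{gather}
\end{theorem}
\begin{proof}
\emph{Step 1: lowering the exponent.} We have $\|\Gamma^If\|_{LE^{*0}_\la}\ls\la^{1/2+}$ and $\|f(t)\|_{L^2}\ls t^{-1/2+}$. Suppose that for some $N\ge\frac12$,
\begin{equation}\label{N}
\|\Gamma^I\psi\|_{LE^0_\la}\ls\la^{N+}\quad\text{for all }I.
\end{equation}
By Proposition \ref{poly} this holds for $N=N_0$. In $\K$ we have $t|T\psi|\ls|S\psi|+|\pa\psi|$. Therefore
\[
\int_{\K\cap\M_\la}|\pa^{\le1}\psi|\,|T\psi|\ls\la^{2N-1+}.
\]
Let $\chi(r)$ vanish for $r\le R/2$ and equal $1$ for $r\ge R$. Put $e(t)=\|\pa(\chi\psi)(t)\|^2_{L^2}$. The $T$-energy of $\chi\psi$ is comparable to $e$, and $[\Box_g,\chi]$ is supported in $\K$. So
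\[
e(\la)\ls\int_1^\la\big(\ep t^{-1}e+t^{-1/2+}e^{1/2}\big)\,dt+\la^{2N-1+}.
\]
By Gronwall's inequality, $e(\la)\ls\la^{2N_1-1+}$ with $N_1=\max(N,1)$. Together with (\ref{N}) in $\K$, this gives $\|\pa\psi\|_{L^2(\M_\la)}\ls\la^{N_1+}$. By Lemma \ref{interp} the same holds in $H^k$. Now (\ref{Q}), (\ref{triv}) and (\ref{K3}) give $\|\psi\|_{LE^0_\la}\ls\la^{N_1-1/2+}$. By Lemma \ref{interp} again, (\ref{N}) holds with $\max(N-\frac12,\frac12)$ in place of $N$. After finitely many steps it holds with $N=\frac12$.

\emph{Step 2: pointwise bounds.} On each dyadic block $\{t\approx\la,\ r\approx r_*\}$, Step 1 says that $\Gamma^I\psi$ and $r\pa\Gamma^I\psi$ have mean square $O(\la^{0+})$. We apply the Sobolev inequality in the directions $S$, $s\pa_s$ and $\Omega_{ij}$, which needs only one radial derivative. For bounded $r_*$ we use $S$ and $\pa_i$ instead. This gives $|\Gamma^I\psi|\ls\tau^{0+}$.

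For $R\le r\le0.9t$, substituting $\pa_t=t^{-1}(S-y^i\pa_i)$ gives
\[
s^2\Box_g=s^2A^{ij}\pa_i\pa_j+\sum_{|\alpha|\le1,\ j\le2}c_{\alpha j}(s\pa_{\by})^\alpha S^j.
\]
The coefficients are bounded with their $Z$ derivatives. The matrix $A^{ij}$ is close to $\delta^{ij}-y^iy^j/t^2$, hence uniformly positive. We apply interior elliptic estimates in $\by$ on the rescaled blocks. Induction on $|\alpha|$, and on $j$ for fixed $|\alpha|$, bounds the mean square of every $(s\pa_{\by})^\alpha S^j\psi$. Thus
\begin{equation}\label{breg}
|Z^I\psi|\ls\tau^{0+}\quad\text{for }r\le0.8t.
\end{equation}

\emph{Step 3: the interior gradient.} Let $w=\chi(r/t)\psi$, where $\chi=1$ for $r\le2t/3$ and $\chi=0$ for $r\ge3t/4$. Then
\[
P_0w=\big(\chi f+[\Box_{g_b},\chi]\psi-g_b^{00}\pa_t^2w\big)-\big(\chi Q\psi+2g_b^{0i}\pa_t\pa_iw\big)=:f_1+f_2.
\]
By (\ref{breg}) and Lemma \ref{source}, $f_1=O(t^{-2+})$ and $f_2=O(t^{-1+}r^{-2})$, also after applying $r\pa_i$. Both are supported in $r\le t$. We move the part of $f_1$ near $r=r_0$ into $f_2$, so that $f_1$ is smooth on $\R^3$. For fixed $t$, let $w_1=\Delta^{-1}f_1$ be its Newtonian potential. Then
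\[
|\pa_{\by}w_1|\ls t^{-1+},\qquad|\pa_{\by}^\alpha\pa_{\by}^2w_1|\ls t^{-2+}(1+r/t)^{-3}.
\]
We have $P_0(w-w_1)=f_2-(P_0-\Delta)w_1$, and the coefficients of $P_0-\Delta$ are $O(r^{-1})$. So (\ref{K4}) gives
\[
\|r^{-1/2}\pa_{\by}(w-w_1)(t)\|_{L^2(r\le t)}\ls t^{-1+}.
\]
Hence $\pa_{\by}\psi$ has root mean square $O(t^{-1+})$ on each dyadic shell in $r\le2t/3$. Interpolating with (\ref{breg}) on the shell makes this bound pointwise. The bound for $\pa_t\psi$ is part of (\ref{breg}). Lemma \ref{interp} now gives the first half of (\ref{d2}).

\emph{Step 4: the wave zone.} Let $s\ge t/3$ and let $\tau$ be large. We have
\begin{equation}\label{LS}
(t+s)L=2S-(t-s)\underline L.
\end{equation}
So each $\pa_\mu$ is a combination of $\underline L$, $S/s$ and $\Omega_{ij}/s$, with coefficients homogeneous of degree zero. By Step 2,
\[
(g^{\mu\nu}-m^{\mu\nu})\pa_\mu\pa_\nu\psi=\beta\underline L^2\psi+O(\tau^{-2+}),\qquad\beta=O(\tau^{-1+}).
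\]
Put $W=\underline L(s\psi)$. Since $s\Box_m\psi=-LW+s^{-1}\Delta_{S^2}\psi$, the equation and Lemma \ref{source} give
\[
(L-\beta\underline L)W=O(\tau^{-1+}).
\]
Along a backward integral curve of $L-\beta\underline L$, both $t$ and $s$ decrease at nearly unit speed. The curve therefore reaches $s=t/3$, or bounded $\tau$, or leaves the support of $\psi$. In each case $W=O(\tau^{0+})$ there. Hence $W=O(\tau^{0+})$ everywhere, and $\pa\psi=O(\tau^{-1+})$. Lemma \ref{interp} gives (\ref{d1}).

It follows that $\underline LW=O(\tau^{0+})$, and then $LW=O(\tau^{-1+})$. By (\ref{LS}), $q\underline LW=O(\tau^{0+})$, that is, $q\underline L^2\psi=O(\tau^{-1+})$. The other second derivatives in the frame above are $O(\tau^{-2+})$ by (\ref{d1}). This completes (\ref{d2}).
\end{proof}

\subsection{wave coordinates}
We now prove parts (1) and (2) of Theorem \ref{main}. First we find $\Lambda$. On the initial hypersurface, let $Y$ and $Y_0$ be the matrices with columns $(\mathsf n,\pa_i\iota)$ and $(\mathsf n_0,\pa_i\iota_0)$. By (\ref{X}), $J:=\pa X/\pa y=Y_0Y^{-1}=I+O(\ep)$ there. The Gauss--Weingarten equations read
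\[
\pa_iY=-\mathsf C_iY+Y\mathsf A_i,\qquad\pa_iY_0=-\mathsf C_i^0Y_0+Y_0\mathsf A^0_i.
\]
Here $\mathsf C_i$ is built from the Christoffel symbols of $g$, and $\mathsf A_i$ from $\mathsf k$ and the Christoffel symbols of $\mathsf g$. Hence
\[
\pa_iJ=J\mathsf C_i-\mathsf C_i^0J+Y_0(\mathsf A_i^0-\mathsf A_i)Y^{-1}.
\]
We have $\mathsf C^0_i=O(r^{-2})$. By (\ref{Hb}) and (\ref{Hc}), $\mathsf C_i-\mathsf C_i^0$ and $\mathsf A_i-\mathsf A_i^0$ are $O(\ep r^{-2+})$. So $\pa_iJ=O(\ep r^{-2+})$, and $J=\Lambda+O(\ep r^{-1+})$ for a constant matrix $\Lambda=I+O(\ep)$. These bounds persist under $r\pa_i$. The metric tends to $m$ at infinity in both charts, so $\Lambda$ is a Lorentz transformation.

Put $\xi=\Lambda^{-1}X-y$. It solves (\ref{xi}), with $\pa\xi=O(\ep r^{-1+})$ and $\xi=O(\ep r^{0+})$ initially. In the wedge $t\le t_0+3c_0r$ we rescale each dyadic piece to unit size and use the local energy estimate. This gives $|(r\pa)^\alpha\xi|\ls\ep r^{0+}$ there. Let $\chi((t-t_0)/r)$ be a cutoff which is forward and equals $1$ for $t\ge t_0+2c_0r$. By Lemma \ref{source}, Theorem \ref{decay} applies to $\ep^{-1}\chi\xi$. We conclude that
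\begin{equation}\label{xiest}
\ep^{-1}\xi\text{ satisfies (\ref{d1}) and (\ref{d2}) on }\M.
\end{equation}

Any two points of $\M$ are joined in $\M$ by a path whose length is comparable to their distance. Since $|\pa\xi|\ls\ep$, the map $x=y+\xi$ is a bi-Lipschitz local diffeomorphism. This proves (1).

Fix a point $\by_*$ with $r=r_0$. Set $z(t)=\xi(t,\by_*)$ for $t\ge t_0$, and cut it off smoothly for earlier times. By (\ref{xiest}), the difference $\bx-\mathbf z(x^0)-\by$ and its derivatives are $O(\ep r\tau^{-1+})$. The derivatives of $g_b$ are $O(r^{-2})$, so
\[
g_b(\bx-\mathbf z(x^0))-g_b(\by)=O(\ep r^{-1}\tau^{-1+}).
\]
On the other hand, the matrix of $g$ in the chart $x$ is
\begin{equation}\label{gx}
(I+\pa\xi)^{-\top}(g_b+h)(I+\pa\xi)^{-1}=g_b(\by)+O(\ep\tau^{-1+}).
\end{equation}
Both bounds persist under differentiation. This proves (2).

\section{Estimate for $z$}
In this section we work in the chart $x$, move indices with $m$, and write $\bar w=w-\frac12(\mathrm{tr}\,w)m$. We rescale the metric by a large factor $\la$ and derive a closed wave equation for its contraction with $x^\mu$. The linearized field of a mass $M'$ with unit velocity $V$ is
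\[
C[M',V]_{\mu\nu}=\frac{2M'(m_{\mu\nu}+2V_\mu V_\nu)}{\sqrt{(V\cdot x)^2+x\cdot x}}.
\]
Let $\mathbf 1$ be the indicator function of $\{|\bx|<x^0\}$, and let $\nu_*=\delta(x^0-|\bx|)/|\bx|$, where $\delta$ is the Dirac measure. Define
\[
C=\mathbf 1\,C[M,e_0]+(1-\mathbf 1)\,C[M_0,\Lambda^{-1}e_0].
\]

\begin{lemma}\label{coulomb}
For $x^0>0$ and $\bx\ne0$ we have $\Box_mC=0$, $\pa^\mu\bar C_{\mu\nu}=-4P_\nu\nu_*$ and $\Box_m\mathbf 1=-2\nu_*$.
\end{lemma}
\begin{proof}
In its own rest frame, each term of $C$ is a function of $x^0-|\bx|$ divided by $|\bx|$. This gives the first identity. The tensor $\bar C[M',V]$ is divergence free. On the light cone, with $L=(1,\bx/|\bx|)$, it satisfies $L^\mu\bar C[M',V]_{\mu\nu}=-4M'V_\nu/|\bx|$. Since $\pa^\mu\mathbf 1=-L^\mu\delta(x^0-|\bx|)$, the second identity follows. The third is a direct computation.
\end{proof}

Let $H=g-m$, and let $\chi$ vanish on $[0,1]$ and equal $1$ on $[2,\infty)$. On $\mathcal U=\{x^0>\frac1{20},\ |x|<3\}$ we define
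\[
\gamma(x)=\la\,\chi(\la^{1/2}|\bx|)\,(H-C)(\la x).
\]
For a distribution $w$ depending on $\la$, we write $w\simeq0$ on an open set if $|\langle w,\phi\rangle|\ls\la^{-\eta+}\|\phi\|_{C^1}$ for all test functions $\phi$ supported there.

\begin{proposition}\label{blow}
On the ball $\mathcal B$ of radius $\frac1{10}$ about $e_0$, we have $x^\mu\gamma_{\mu\nu}+4P_\nu\simeq0$.
\end{proposition}
\begin{proof}
Consider the region $\la\mathcal U\cap\{|\bx|\ge\la^{1/2}\}$. By (\ref{Hb}), (\ref{xiest}), (\ref{gx}) and (\ref{LS}),
\begin{equation}\label{H}
\begin{aligned}
|H-C|+r|\pa(H-C)|&\ls\la^{-1+}&&\text{for }r\le t/2,\\
|H|+q|\pa H|+\la|\bar\pa H|+|x^\mu\pa_\mu H|&\ls\la^{-1+}&&\text{for }r\ge t/2.
\end{aligned}
\end{equation}
It does not matter whether $q$ and $\bar\pa$ refer to $x$ or to $y$, because $\xi=O(\la^{0+})$ and $\pa\xi=O(\la^{-1+})$.

Condition (\ref{WC}) says that $\mathfrak h^{\alpha\beta}=\sqrt{|g|}\,g^{\alpha\beta}-m^{\alpha\beta}$ is divergence free. Hence $\pa^\mu\bar H_{\mu\nu}=O(|H||\pa H|)$. By \cite[Proposition 3.1]{LR2}, equation (\ref{REE}) can be written as
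\[
\Box_mH_{\mu\nu}=\Pi(\pa_\mu H,\pa_\nu H)+\mathcal Q_{\mu\nu}(\pa H,\pa H)-\pa_\alpha(\mathfrak h^{\alpha\beta}\pa_\beta H_{\mu\nu})+O(|H||\pa H|^2).
\]
Here $\Pi$ is a constant bilinear form and $\mathcal Q$ is a sum of standard null forms. The trace of the first term is also a null form. For $r\ge t/2$, null forms are bounded by $|\pa H||\bar\pa H|$.

By (\ref{H}), $|\pa H|^2$ has $L^1$ norm $O(\la^{1/2+})$ on the part $r\le t/2$. On the part $r\ge t/2$, the null forms, the cubic terms and $\la^{-1}x^\mu\Pi(\pa_\mu H,\pa_\nu H)$ are $O(\la^{-3+}q^{-1})$. They have $L^1$ norm $O(\la^{0+})$. On both parts $|H||\pa H|$ has $L^1$ norm $O(\la^{1+})$. The commutators of the cutoff with $\Box_m$ and with $\pa$, applied to $H-C$, have $L^1$ norms $O(\la^{1/2+})$ and $O(\la^{1+})$. Rescaling multiplies $L^1$ norms by $\la^{-1}$ in $\Box_m\gamma$. It multiplies them by $\la^{-2}$ in $\pa\gamma$ and under the divergence sign. Since $\eta\le\frac12$, Lemma \ref{coulomb} gives on $\mathcal U$
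\[
\Box_m\mathrm{tr}\,\gamma\simeq0,\qquad x^\mu\Box_m\bar\gamma_{\mu\nu}\simeq0,\qquad\pa^\mu\bar\gamma_{\mu\nu}-4P_\nu\nu_*\simeq0.
\]
Consequently
\[
\Box_m\big(x^\mu\bar\gamma_{\mu\nu}+4P_\nu\mathbf 1\big)=x^\mu\Box_m\bar\gamma_{\mu\nu}+2\pa^\mu\bar\gamma_{\mu\nu}-8P_\nu\nu_*\simeq0.
\]

In the chart $X$, both $g$ and $g_{b_0}$ solve (\ref{REE}). By (\ref{Hc}) and (\ref{X}), their Cauchy data differ by $O(r^{-1-\eta})$, with one more power of decay for each derivative. The local energy estimate on rescaled dyadic pieces propagates this bound to $|\bx|\ge2x^0>0$. By Lemma \ref{kerr}, $\gamma=O(\la^{-\eta})$ on this part of $\mathcal U$.

Let $w$ be $\mathrm{tr}\,\gamma$ or $x^\mu\bar\gamma_{\mu\nu}+4P_\nu\mathbf 1$. For $\phi\in C_c^\infty(\mathcal B)$, let $\Phi$ be the advanced solution of $\Box_m\Phi=\phi$. Then $\|\Phi\|_{C^1(\mathcal U)}\ls\|\phi\|_{C^1}$. Let $\chi_1(x^0)$ vanish for $x^0\le\frac1{15}$ and equal $1$ for $x^0\ge\frac1{10}$. We have
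\[
\langle w,\phi\rangle=\langle\Box_mw,\chi_1\Phi\rangle-\langle w,[\Box_m,\chi_1]\Phi\rangle.
\]
By the strong Huygens principle, the last test function is supported in $|\bx|\ge2x^0$. So $w\simeq0$ on $\mathcal B$. Combining the two choices of $w$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (3)]
Put $w_\nu=x^\mu\gamma_{\mu\nu}$. A direct computation shows
\[
\mathcal A_\mu:=x^\alpha x^\beta\Big(\pa_\alpha\gamma_{\beta\mu}-\frac12\pa_\mu\gamma_{\alpha\beta}\Big)=x^\alpha\pa_\alpha w_\mu-\frac12\pa_\mu(x^\alpha w_\alpha).
\]
The right side equals $2P_\mu$ when $w=-4P$. Let $\kappa=\eta/12$. Let $\phi$ be a bump function of integral one, supported in a ball of radius $\frac12\la^{-\kappa}$ about $(1,\la^{-\kappa},0,0)$. Then $\|\phi\|_{C^2}\ls\la^{6\kappa}$, and Proposition \ref{blow} gives
\begin{equation}\label{A1}
\langle\mathcal A_\mu,\phi\rangle=2P_\mu+O(\la^{-\eta/2+}).
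\end{equation}

We now evaluate $\mathcal A_\mu$ pointwise. On $\la\operatorname{supp}\phi$ we have $r\approx\la^{1-\kappa}$ and $|t-\la|\ls\la^{1-\kappa}$. By Lemma \ref{kerr}, (\ref{xiest}) and (\ref{gx}),
\begin{equation}\label{lin}
(H-C)_{\mu\nu}=h_{\mu\nu}-\pa_\mu\xi_\nu-\pa_\nu\xi_\mu+O(r^{-2}\la^{0+}),
\end{equation}
and the derivative of the error is $O(r^{-3}\la^{0+})$. By (\ref{Ha}), $\la^2|\pa h|\ls\la^{-\kappa\eta}$. Thus, in the unscaled variables,
\[
\mathcal A_\mu=-x^\alpha x^\beta\pa_\alpha\pa_\beta\xi_\mu+O(\la^{-\kappa\eta}).
\]
By (\ref{d2}), $|\pa^2\xi|\ls r^{-1}\la^{-1+}$, $|\pa\pa_t\xi|\ls\la^{-2+}$ and $|\pa\pa_t^2\xi|\ls\la^{-3+}$ for $t\approx\la$ and $r\le t/2$. Hence
\[
x^\alpha x^\beta\pa_\alpha\pa_\beta\xi=\la^2z''(\la)+O(\la^{-\kappa+}).
\]
Comparing with (\ref{A1}), we obtain
\[
\la^2z''(\la)=-2P+O(\la^{-\eta^2/12}).
\]
Since $z'\to0$, two integrations prove (3).
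\end{proof}

To derive (\ref{center}), write $V=\Lambda e_0=V^0(1,\mathbf v)$. In the chart $X$ the center follows the curve
\[
\Lambda\big(te_0+z(t)\big)=(t-2M\log t)V+2M_0e_0\log t+\mathrm{const}+o(1).
\]
Eliminating $t$ gives (\ref{center}). Finally, at $r=t^{3/4}$, (\ref{lin}) shows that the $00$ component of the difference in Theorem \ref{main} (2) is $4P^0/t+o(1/t)$. So the rate in (2) is optimal up to $\delta$ whenever the radiated energy $P^0$ is nonzero.

\appendix
\section{derivation of the inhomogeneous estimates}
\begin{proof}[Proof of Corollary \ref{inhom}]
Estimate (\ref{K1}) follows from Theorem \ref{DRSR} and Duhamel's formula. For (\ref{K2}), we first interpolate the local decay with the boundedness of higher energies. For data supported in $r\le R'$ this gives
\[
\|\pa^{\le k+1}\psi(t)\|_{L^2(r\le R')}\ls(1+t)^{-5/4}E_{k'}(0).
\]
The rate is integrable. So for $f$ supported in $r\le R'$, Duhamel's formula and Young's inequality give
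\begin{equation}\label{loc}
\|\psi\|_{H^{k+1}(r\le R')}\ls\|f\|_{H^{k'}},
\end{equation}
after increasing $k'$.

Let $g'$ be a stationary metric on $\R^{1+3}$ which interpolates between $m$ for $r\le R'/8$ and $g_b$ for $r\ge R'/4$. For $R'$ large it is a small long range perturbation of $m$. Hence (\ref{K2}) holds for $g'$, by the local energy estimate of \cite{MT} and commutation with $\pa$. Let $\chi(r)$ vanish for $r\le R'/2$ and equal $1$ for $r\ge R'$. For general $f$, solve $\Box_{g'}\psi'=\chi f$ forward in time. Then
\[
\Box_{g_b}(\psi-\chi\psi')=(1-\chi^2)f-[\Box_{g_b},\chi]\psi'
\]
is supported in $r\le R'$. So (\ref{loc}) bounds $\psi$ in $r\le R'$. The estimate for $g'$, applied to $\chi\psi$, bounds it for $r\ge R'$.
\end{proof}

\section{Computation}
\begin{proof}[Proof of Lemma \ref{kerr}]
From (\ref{G}),
\[
\varrho^2\Box_{g_b}=\pa_r\Delta_b\pa_r+2(r^2+a^2)\pa_v\pa_r+2a\pa_r\pa_\varphi+2r\pa_v+a^2\sin^2\theta\,\pa_v^2+2a\pa_v\pa_\varphi+\Delta_{S^2}.
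\]
With $\mathbf a$ along the third axis, $y^3=(r-M)\cos\theta$ and $y^1+iy^2=(r-M+ia)e^{i\varphi}\sin\theta$. The level sets of $r>M$ are confocal ellipsoids. Both functions solve the wave equation, because $\Delta_b'=2(r-M)$ and $\Delta_{S^2}=-2$ on them.

Write $t=v-\mathsf f(r)$, so that $\mathsf f'=(r+r_+)/(r-r_-)>1$. Then $\Delta_b\mathsf f'=r^2-r_+^2$, and
\begin{align*}
\varrho^2\Box_{g_b}t&=2r-(\Delta_b\mathsf f')'=0,\\
\varrho^2g_b^{-1}(dt,dt)&=-\mathsf f'\,(r^2+r_+^2+2a^2)+a^2\sin^2\theta<0.
\end{align*}
The components of $g_b$ are smooth in $(1/s,\by/s)$. By scaling, the coefficient of $1/s$ is linear in $(M,\mathbf a)$, since $r_-$ enters $\mathsf f'$ only at second order. This coefficient vanishes for $M=0$, where $y$ is a Cartesian chart of flat space. For $\mathbf a=0$, (\ref{G}) gives $g_b^{00}=-1-2M/s$, $g_b^{0i}=0$ and $g_b^{ij}=(1-2M/s)\delta^{ij}$, up to $O(r^{-2})$.
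\end{proof}

\end{document}
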